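\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[tm]{Remark}

\begin{document}

\begin{abstract}
We determine the sampling sets of the shift-invariant space generated by an arbitrary continuous, integrable, totally positive function $g$, and the Gabor frames of $g$ over semi-regular sets $\Lambda\times\beta\bZ$.

Beurling's density theorems hold precisely when $g$ is not of finite type: every separated set of lower density $>1$ is then sampling, and every separated set of upper density $<1$ is interpolating. For every $g$ and at every density, including the critical one, we characterize the sampling sets by a condition on contiguous minors. For the Gaussian it reduces to a condition of Avdonin type.

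If $g$ has order $r\in\{2,3,\dots,\infty\}$ and $\Lambda=\{\lambda_j\}$ is separated, the time-frequency shifts of $g$ along $\Lambda\times\beta\bZ$ form a frame if and only if $D^-(\Lambda)>\beta$ and $\beta\sup_j(\lambda_{j+m}-\lambda_j)<m+r-1$ for all $m\ge1$.

The main tool is a local rule of signs for infinite sums of translates of $g$.
\end{abstract}

\title[Sampling and Gabor frames for totally positive functions]{Sampling Sets and Semi-regular Gabor Frames for All Totally Positive Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Nonuniform sampling}

The lower Beurling density of a set $\Lambda\subseteq\bR$ is
\[
D^-(\Lambda)=\liminf_{R\to\infty}\inf_{x\in\bR}\frac{\#(\Lambda\cap[x,x+R])}{R},
\]
and the upper density $D^+(\Lambda)$ is defined with $\limsup$ and $\sup$. By Beurling's theorem \cite{Be}, a separated set with $D^-(\Lambda)>1$ determines the functions with spectrum in $[-1/2,1/2]$ in a stable way. The shift-invariant spaces
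\[
V^p(g)=\Big\{f=\sum_{k\in\bZ}c_k\,g(\cdot-k):\ c\in\ell^p(\bZ)\Big\},\qquad 1\le p\le\infty,
\]
also have one degree of freedom per unit length, and one would like to know for which generators the same conclusion holds. We call $\Lambda$ \emph{sampling} for $V^p(g)$ if $\|f|_\Lambda\|_p\asymp\|c\|_p$. We call it \emph{interpolating} if every sequence in $\ell^p(\Lambda)$ is of the form $f|_\Lambda$, and \emph{complete interpolating} if it has both properties.

In this paper a \emph{totally positive function} is a nonzero continuous $g\in L^1(\bR)$ such that $\det(g(x_i-y_j))\ge0$ for all $x_1<\dots<x_n$ and $y_1<\dots<y_n$. By Schoenberg's theorem \cite{Sch}, a positive multiple of $g$ has the Laplace transform
\begin{equation}\label{eq:sch}
\int_\bR g(x)e^{-sx}\,dx=e^{\gamma s^2-\delta s}\prod_{j\ge1}\frac{e^{\delta_js}}{1+\delta_js},
\end{equation}
where $\gamma\ge0$, $\delta,\delta_j\in\bR$ and $0<\gamma+\sum\delta_j^2<\infty$. The \emph{order} $r$ of $g$ is $\infty$ if $\gamma>0$, and is the number of nonzero $\delta_j$ if $\gamma=0$. Continuity excludes only the one-sided exponentials, for which $r=1$. The functions of finite order are those of \emph{finite type}. Those with $\gamma>0$ and finitely many nonzero $\delta_j$ are said to be of \emph{Gaussian type}.

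Gr\"ochenig, Romero, and St\"ockler \cite{GRS} proved Beurling's sampling theorem for generators of Gaussian type and for the hyperbolic secant, and the interpolation theorem for the Gaussian. Further explicit generators, related to the hyperbolic secant, were treated by Baranov and Belov \cite{BB} and by Ulanovskii and Zlotnikov \cite{UZ}. For general totally positive $g$, the strongest result known to us is the Kadets-type theorem of de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska, and Taylor \cite{DGLST}. It states that $\{k+t_k\}$ is complete interpolating if $\sup_k|t_k-t_*|<1/2$, where $t_*$ depends on $g$. A set with a single gap of length $2$ contains no such sequence, however large its density.

Our first result identifies the totally positive generators for which density alone suffices.

\begin{tm}\label{tm:density}
Let $g$ be totally positive of infinite order, let $\Lambda\subseteq\bR$ be separated, and let $1\le p\le\infty$.

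(a) If $D^-(\Lambda)>1$, then $\Lambda$ is sampling for $V^p(g)$.

(b) If $D^+(\Lambda)<1$, then $\Lambda$ is interpolating for $V^p(g)$.

For every $g$ of finite order both statements are false.
\end{tm}

The threshold cannot be improved, since $D^-(\Lambda)\ge1$ is necessary for sampling and $D^+(\Lambda)\le 1$ is necessary for interpolation (see \cite{AG,GRS}). Theorem~\ref{tm:pairs} below is more general. It allows nonuniform shifts of $g$, and it gives the exact additional condition needed for finite order.

Density does not decide the case $D^-(\Lambda)=1$. To include it, we associate to an increasing sequence $(\lambda_j)_{j\in\bZ}$ and a finite interval $J\subseteq\bZ$ the minors
\[
\Delta_J=\det\big(g(\lambda_i-j)\big)_{i,j\in J},\qquad
\Delta_J^{\pm}=\det\big(g(\lambda_i-(j\pm1))\big)_{i,j\in J}.
\]
We say that the sequence is \emph{balanced} if
\begin{itemize}
\item[(B1)] $\inf\{\Delta_J:\#J=n\}>0$ for every $n\ge1$, and
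\item[(B2)] there are $C>0$ and $0<q<1$ with $\Delta_J^\pm\le Cq^{\#J}\Delta_J$ for all $J$.
\end{itemize}

\begin{tm}\label{tm:critical}
Let $g$ be totally positive of any order, let $\Lambda$ be separated, and let $1\le p\le\infty$.

(a) $\Lambda$ is complete interpolating for $V^p(g)$ if and only if it can be enumerated as a balanced sequence.

(b) $\Lambda$ is sampling for $V^p(g)$ if and only if it contains a balanced sequence.
\end{tm}

Complete interpolating sequences had been described for the Gaussian by Baranov, Belov, and Gr\"ochenig \cite{BBG}, and for functions of hyperbolic secant type in \cite{BB}. For the Gaussian, (B2) is the condition of \cite{BBG} on the averages of $\lambda_j-j$. For other generators these averages do not decide the question (Remark~\ref{rem:avd}).

\subsection{Gabor analysis}

For $\beta>0$ let
\[
\cG(g,\Lambda\times\beta\bZ)=\{e^{2\pi i\beta kt}g(t-\lambda):\lambda\in\Lambda,\ k\in\bZ\}.
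\]
When $\Lambda=\alpha\bZ$ and $g$ is totally positive, this family is a frame for $L^2(\bR)$ if and only if $\alpha\beta<1$. This was shown for finite type in \cite{GS}, for Gaussian type in \cite{GRS}, for rational $\alpha\beta$ in \cite{Gr}, and in general in \cite{DGLST}. For nonuniform $\Lambda$, characterizations were available for the special windows of \cite{GRS,BB,UZ}. Recently Belov and Semenov \cite{BS} found one for the Poisson kernel, and thus, by the Fourier transform, for the window $e^{-c|x|}$ of order $2$. The next theorem covers all totally positive windows.

\begin{tm}\label{tm:gabor}
Let $g$ be totally positive of order $r\in\{2,3,\dots,\infty\}$, let $\beta>0$, and let $\Lambda=\{\lambda_j\}$ be a separated set, enumerated increasingly.

(a) $\cG(g,\Lambda\times\beta\bZ)$ is a frame for $L^2(\bR)$ if and only if
\[
D^-(\Lambda)>\beta\quad\text{and}\quad \beta\sup_j(\lambda_{j+m}-\lambda_j)<m+r-1\ \text{ for all } m\ge1 .
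\]

(b) $\cG(g,\Lambda\times\beta\bZ)$ is a Riesz sequence if and only if
\[
D^+(\Lambda)<\beta\quad\text{and}\quad \beta\inf_j(\lambda_{j+m}-\lambda_j)>m-r+1\ \text{ for all } m\ge1 .
\]
For $r=\infty$ only the density conditions remain.
\end{tm}

With $\Lambda=\alpha\bZ$ we obtain a new proof of the lattice theorem of \cite{DGLST}. Sets $\Lambda$ that are not separated are dealt with in Remark~\ref{rem:nonsep}. We make no claim about sets that are irregular in both time and frequency.

\subsection{Totally positive functions}

A finite sum of translates of $g$ has no more sign changes than its coefficients. For infinite sums this says nothing, because the remote terms might create zeros in any given interval. We show that along suitable intervals they create only boundedly many (Theorem~\ref{tm:zeros}). The following consequence was proved for Gaussian type in \cite{GRS}.

\begin{tm}\label{tm:zerodens}
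Let $g$ be totally positive of infinite order. The real zero set of a nonzero $f\in V^\infty(g)$ has lower Beurling density at most $1$.
\end{tm}

\subsection{Methods}

(i) \emph{Reduction to uniqueness.} From \cite{GRS} we take the passage from Gabor families to sampling, the use of Beurling's weak limits, and the removal of factors of \eqref{eq:sch} by Rolle's theorem. In \cite{GRS} all factors are removed and the remaining Gaussian is handled by complex analysis. This is not possible for an infinite product, because each factor costs one zero.

\smallskip
(ii) \emph{Comparison of determinants.} We remove a fixed number of factors and then estimate the effect of a remote translate on a determinant. Total positivity makes this effect monotone in all nodes, so that the worst case is a Toeplitz matrix. The resulting bound does not depend on the size of the determinant. This is the main new step.

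\smallskip
(iii) \emph{Totally nonnegative matrices.} Theorem~\ref{tm:critical} is close in spirit to the theorem of de Boor, Jia, and Pinkus \cite{BJP} on the main diagonal of an invertible bi-infinite totally nonnegative matrix. We select nodes by equioscillation. This idea is due to Demko \cite{De}, and Krishtal and Wu \cite{KW} recently used alternation to construct interpolation nodes for totally positive kernels.

\smallskip
Section~\ref{sec:prelim} collects the results that we quote. Zeros are counted in Section~\ref{sec:zeros}. Sections~\ref{sec:samp}, \ref{sec:crit}, and \ref{sec:gabor} contain the proofs of Theorems~\ref{tm:density}, \ref{tm:critical}, and \ref{tm:gabor}. Two elementary lemmas are proved in the Appendix.

\section{Totally positive functions, sampling, and Gabor families}\label{sec:prelim}

A set is \emph{$h$-separated} if its points have mutual distance at least $h$, and \emph{separated} if this holds for some $h>0$. It is \emph{relatively separated} if it has boundedly many points in intervals of length $1$. We write $D=d/dx$ and $\check g(x)=g(-x)$. For increasing $n$-tuples $\bx,\by$ we put
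\[
g[\bx\mid\by]=\det\big(g(x_i-y_j)\big)_{i,j=1}^n .
\]

\subsection{Totally positive functions}

We normalize $g$ so that \eqref{eq:sch} holds. The formula is valid whenever $1+\delta_j\operatorname{Re}s>0$ for all $j$. The following facts are standard \cite{Sch,Ka}. The function $g$ is a log-concave probability density of variance $2\gamma+\sum\delta_j^2$. It is Lipschitz, and $g$ and $g'$ decay exponentially. If $r=\infty$, then $g$ is smooth and all derivatives decay exponentially. Translation, dilation, and reflection preserve total positivity and the order. Since $\hat g$ has no real zeros, $\|f\|_p\asymp\|c\|_p$ on $V^p(g)$.

We call $g$ \emph{strictly} totally positive if all $g[\bx\mid\by]$ are positive.

\begin{tm}[Schoenberg--Whitney \cite{SW}]\label{tm:sw}
If $\gamma>0$ or $\sum|\delta_j|=\infty$, then $g$ is strictly totally positive. Otherwise translate $g$ so that its Laplace transform is $\prod(1+\delta_js)^{-1}$, and let $k,l\le\infty$ be the numbers of positive and of negative $\delta_j$. Then $g[\bx\mid\by]>0$ if and only if $x_{i-k}<y_i<x_{i+l}$ for all $i$, where inequalities with an index out of range are omitted.
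\end{tm}

In particular, convolution with narrow Gaussians approximates $g$ uniformly by strictly totally positive functions. \emph{Functions of finite order will always be translated as in Theorem~\ref{tm:sw}.}

For $g$ of infinite order, let $g_N$ be the totally positive function with Laplace transform
\[
e^{\gamma s^2}\Pi_N(s),\qquad \Pi_N(s)=\prod_{j>N}\frac{e^{\delta_js}}{1+\delta_js}.
\]
Then
\begin{equation}\label{eq:gN}
\prod_{j\le N}(1+\delta_jD)\,g=g_N(\cdot-\tau),\qquad\tau=\delta-\sum_{j\le N}\delta_j .
\end{equation}
By Theorem~\ref{tm:sw}, for all large $N$ either $G=g_N$ or $G=\check g_N$ has one of the following properties.
\begin{itemize}
\item[(S)] $G$ is strictly totally positive.
\item[(R)] For some $\omega<0$, $G$ vanishes on $(-\infty,\omega]$, and $G[\bx\mid\by]>0$ whenever $x_i-y_i>\omega$ for all $i$.
\end{itemize}

\subsection{Matrices}

We use three classical facts \cite{Pi}. Let $M$ be a square matrix, and let $M^{I}_{J}$ denote $M$ with the rows in $I$ and the columns in $J$ deleted. For $i<i'$ and $j<j'$ the Desnanot--Jacobi identity reads
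\begin{equation}\label{eq:dj}
\det M\,\det M^{i,i'}_{j,j'}=\det M^i_j\,\det M^{i'}_{j'}-\det M^i_{j'}\,\det M^{i'}_j .
\end{equation}
Suppose that $M$ is totally nonnegative, that is, all its minors are $\ge0$. Then $\det M$ is at most the product of the determinants of the diagonal blocks, for any partition into consecutive blocks (\emph{Fischer's inequality}). If $M$ is also invertible, then $(-1)^{i+j}(M^{-1})_{ij}\ge0$ (\emph{checkerboard property}).

\subsection{The connection with sampling and Gabor families}

For relatively separated sets $X,Y$, the matrix
\[
P_{X,Y}(g)=\big(g(x-y)\big)_{x\in X,\,y\in Y}
\]
is bounded from $\ell^p(Y)$ to $\ell^p(X)$. By definition, $\Lambda$ is sampling if and only if $P_{\Lambda,\bZ}(g)$ is bounded below. By duality, $\Lambda$ is interpolating if and only if the transpose $P_{\bZ,\Lambda}(\check g)$ is bounded below for the conjugate exponent.

The next statements are quoted from \cite[Proposition~8.1]{GOR}, \cite[Section~2]{GRS}, and \cite{AFK,GOR}, respectively. They apply because the exponential decay of $g$ and $g'$ places $g$ in the Wiener amalgam space and in the modulation space $M^1$.

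\begin{prop}\label{prop:known}
Let $g$ be totally positive and let $X,Y,\Lambda$ be relatively separated.

(a) If $P_{X,Y}(g)$ is bounded below on one $\ell^p(Y)$, $1\le p\le\infty$, then it is bounded below on all of them.

(b) $\cG(g,(-\Lambda)\times\bZ)$ is a frame if and only if $P_{\Lambda+x,\bZ}(g)$ is bounded below on $\ell^2$ for every $x\in\bR$. It is a Riesz sequence if and only if the same holds for $P_{\bZ,\Lambda+x}(\check g)$. In both cases the lower bound can be taken independent of $x$.

(c) If $\cG(g,\Lambda\times\bZ)$ is a frame, then $D^-(\Lambda)>1$. If it is a Riesz sequence, then $D^+(\Lambda)<1$.
\end{prop}

In view of (a) we usually omit the exponent $p$.

\section{Zeros of sums of translates}\label{sec:zeros}

\subsection{The effect of a remote translate}

The first lemma says that the quotient $G[\bx\mid\by,t]/G[\bx\mid\by,b]$ increases when the nodes $\bx,\by$ move to the right. Its proof is in the Appendix.

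\begin{lemma}\label{lem:mono}
Let $G$ be totally positive and $b<t$. Let $\bx,\bx^*$ be increasing $n$-tuples, and let $\by,\by^*$ be increasing $(n-1)$-tuples in $(-\infty,b)$. If $x_i\le x_i^*$ and $y_j\le y_j^*$ for all $i,j$, then
\[
G[\bx\mid\by,t]\;G[\bx^*\mid\by^*,b]\le G[\bx\mid\by,b]\;G[\bx^*\mid\by^*,t].
\]
\end{lemma}

The point of the next estimate is that $N$ and $L$ do not depend on $n$.

\begin{lemma}\label{lem:tail}
Let $g$ have infinite order and let $h>0$. For every sufficiently large $N$ there is $L>0$ such that $G=g_N$ has the following properties. Let $x_1<\dots<x_n$, and let $a=y_1<\dots<y_n=b$ be $h$-separated.

(a) If $x_i\le b-L-(n-i)h$ for all $i$, and $t\ge b+h$, then
\[
G[\bx\mid y_1,\dots,y_{n-1},t]\le10^{-(t-b)/h}\,G[\bx\mid y_1,\dots,y_n].
\]

(b) If $x_i\ge a+L+(i-1)h$ for all $i$, and $t\le a-h$, then
\[
G[\bx\mid t,y_2,\dots,y_n]\le10^{-(a-t)/h}\,G[\bx\mid y_1,\dots,y_n].
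\]
\end{lemma}

\begin{proof}
Part (b) is part (a) for $\check g$, and both statements persist when $L$ is increased. So we prove (a), and we may take $b=0$. We will choose a number $u$, independent of $n$, and then any $L>|u|$. Put
\[
x_i^*=u-(n-i)h,\qquad y_j^*=-(n-j)h .
\]
Then $x_i\le x_i^*$ and $y_j\le y_j^*$. Define
\[
T=\big(G(u+(i-j)h)\big)_{i,j=1}^n,\qquad v_i=G(u-(n-i)h-t).
\]
By Lemma~\ref{lem:mono} and Cramer's rule, it suffices to show that $T$ is invertible and
\begin{equation}\label{eq:toep}
|(T^{-1}v)_n|\le10^{-t/h}\qquad(t\ge h).
\end{equation}

\emph{Case $\gamma=0$.} Let $u$ be a point where $G$ is maximal. The variance $\sigma^2=\sum_{j>N}\delta_j^2$ of $G$ tends to $0$ as $N\to\infty$, and Chebyshev's inequality gives $4\sigma G(u)\ge3/4$. On the other hand $hG(u\pm h)\le1$, because $G$ is a unimodal probability density. Hence $G(u\pm h)\le G(u)/20$ for large $N$. By log-concavity,
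\[
G(u+x)\le20^{-|x|/h}G(u)\qquad(|x|\ge h).
\]
The off-diagonal entries in a row of $T$ therefore add up to less than $G(u)/2$, and $\|T^{-1}\|_{\infty\to\infty}\le2/G(u)$. Since $\|v\|_\infty\le20^{-t/h}G(u)$, we obtain $|(T^{-1}v)_n|\le2\cdot20^{-t/h}\le10^{-t/h}$.

\emph{Case $\gamma>0$.} For $\theta\in[0,2\pi]$ put $\xi_m=(\theta+2\pi m)/h$, and define
\[
\kappa=\frac1{2h}\min_\theta\sum_{m\in\bZ}e^{-\gamma\xi_m^2}>0,\qquad
K=\frac2h\sum_{m\in\bZ}e^{-\gamma(2\pi m/h)^2}.
\]
Fix $s>0$ with $e^{sh}\ge10\max(1,K/\kappa)$, and set
\[
u=-2\gamma s,\qquad H(x)=e^{\gamma s^2-sx}G(x+u).
\]
For large $N$ we have $|\delta_j|s<1/2$ for all $j>N$. The Laplace transform of $H$ at $i\xi$ is then $e^{-\gamma\xi^2}\Pi_N(s+i\xi)$. Moreover $\Pi_N\to1$ locally uniformly, and $|\Pi_N(s+i\xi)|\le\Pi_N(s)\le2$ for large $N$. By Poisson summation,
\[
\sum_{k\in\bZ}H(kh)e^{-ik\theta}=\frac1h\sum_{m\in\bZ}e^{-\gamma\xi_m^2}\,\Pi_N(s+i\xi_m),
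\]
and for large $N$ the real part of this function is at least $\kappa$ for all $\theta$. Thus $T_H=(H((i-j)h))_{i,j=1}^n$ satisfies $\operatorname{Re}\langle T_Hc,c\rangle\ge\kappa\|c\|_2^2$, and $\|T_H^{-1}\|_{2\to2}\le1/\kappa$.

Poisson summation also gives $\sum_kH(x+kh)\le K$ for all $x$. Hence the vector $w_i=H(-(n-i)h-t)$ has $\|w\|_2\le K$. With $E=\operatorname{diag}(e^{shi})_{i=1}^n$ we have
\[
T=e^{-\gamma s^2}ET_HE^{-1},\qquad v=e^{-\gamma s^2-snh-st}Ew .
\]
Therefore $|(T^{-1}v)_n|=e^{-st}|(T_H^{-1}w)_n|\le(K/\kappa)e^{-st}$, and \eqref{eq:toep} follows from the choice of $s$.
\end{proof}

\subsection{Infinite order}

\begin{tm}\label{tm:zeros}
Let $g$ have infinite order, let $Y$ be separated, and let $0\ne c\in\ell^\infty(Y)$. Suppose that $f=\sum_{y\in Y}c_y\,g(\cdot-y)$ vanishes on a relatively separated set $X$. Then there are a constant $C$ and arbitrarily long compact intervals $I$ such that
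\[
\#(X\cap I)\le\#(Y\cap I)+C .
\]
\end{tm}

\begin{proof}
We may assume that $c$ is real and, after shrinking $Y$, that all $c_y$ are nonzero. Choose $h,K>0$ such that $Y$ is $h$-separated and
\begin{equation}\label{eq:sparse}
\#(X\cap I)\le|I|/h+K\quad\text{for all compact intervals } I .
\end{equation}
Take $N$ large and $L$ as in Lemma~\ref{lem:tail}. After reflecting $g$, $X$ and $Y$ if necessary, $G=g_N$ satisfies (S) or (R). In case (R) we increase $L$ so that $L\ge|\omega|$.

\smallskip\noindent
\textbf{Step 1.} \emph{Removal of $N$ factors.} Let $F=\sum_yc_yG(\cdot-y)$. By \eqref{eq:gN}, $F(\cdot-\tau)=\prod_{j\le N}(1+\delta_jD)f$. For $\delta_j\ne0$ we have $1+\delta_jD=\delta_je^{-x/\delta_j}De^{x/\delta_j}$. So if $\xi_1<\dots<\xi_{n+N}$ are zeros of $f$, Rolle's theorem produces zeros $x_1<\dots<x_n$ of $F$ with
\begin{equation}\label{eq:rolle}
\xi_i\le x_i+\tau\le\xi_{i+N}.
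\end{equation}
If $Y$ is finite, then (S) or (R) shows that $F$ has fewer than $\#Y$ zeros to the right of $\max Y$. Then $f$ has finitely many zeros on some half-line, and we are done. From now on $Y$ is infinite.

\smallskip\noindent
\textbf{Step 2.} \emph{Choice of the interval.} Call $b\in Y$ \emph{right dominant} if $|c_y|\le2^{(y-b)/h}|c_b|$ for all $y\in Y$ with $y>b$. Every half-line $[t,\infty)$ that meets $Y$ contains such a point, namely one at which $|c_y|2^{-y/h}$ is maximal over $Y\cap[t,\infty)$. Left dominant points are defined symmetrically. As $Y$ is unbounded, there are pairs $a<b$ with $a$ left dominant, $b$ right dominant, and $b-a$ arbitrarily large. For such a pair, the separation of $Y$ and $\sum_{k\ge1}5^{-k}=1/4$ give
\begin{equation}\label{eq:dom}
\sum_{y<a}|c_y|\,10^{-(a-y)/h}\le\frac{|c_a|}4,\qquad
\sum_{y>b}|c_y|\,10^{-(y-b)/h}\le\frac{|c_b|}4 .
\end{equation}
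Let $a=y_1<\dots<y_n=b$ be the points of $Y\cap[a,b]$, and put $L'=L+|\tau|+Kh$. We claim that
\begin{equation}\label{eq:claim}
\#(X\cap[a+L',b-L'])<n+N .
\end{equation}
This proves the theorem with $I=[a,b]$ and $C=N+2(L'/h+K)$.

Suppose instead that $\xi_1<\dots<\xi_{n+N}$ lie in $X\cap[a+L',b-L']$. By \eqref{eq:sparse}, $\xi_i\ge a+L'+(i-K)h$ and $\xi_{i+N}\le b-L'-(n-i+1-K)h$. The zeros of $F$ in \eqref{eq:rolle} therefore satisfy
\[
a+L+(i-1)h\le x_i\le b-L-(n-i)h\qquad(1\le i\le n),
\]
so both parts of Lemma~\ref{lem:tail} apply to them.

\smallskip\noindent
\textbf{Step 3.} \emph{Case (S).} Split $F=u_1+\dots+u_n$, where $u_1$ contains the terms with $y\le a$, $u_n$ contains those with $y\ge b$, and $u_j=c_{y_j}G(\cdot-y_j)$ for $1<j<n$. The columns of $(u_j(x_i))$ add up to zero, so its determinant vanishes. We expand the first and last columns and divide by $c_{y_2}\cdots c_{y_{n-1}}$, which gives
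\begin{equation}\label{eq:expand}
\sum_{y\le a}\ \sum_{y'\ge b}c_yc_{y'}\,G[\bx\mid y,y_2,\dots,y_{n-1},y']=0 .
\end{equation}
Let $\Delta=G[\bx\mid y_1,\dots,y_n]>0$. By Lemma~\ref{lem:tail}(a) and then (b), the determinant in \eqref{eq:expand} is at most $10^{-(y'-b)/h}10^{-(a-y)/h}\Delta$. The term $(y,y')=(a,b)$ has modulus $|c_ac_b|\Delta$. By \eqref{eq:dom}, all other terms together have modulus at most $((5/4)^2-1)|c_ac_b|\Delta=\frac9{16}|c_ac_b|\Delta$. This contradicts \eqref{eq:expand}.

\smallskip\noindent
\textbf{Step 4.} \emph{Case (R).} Let $y_{n+1}$ be the successor of $b$ in $Y$, or $+\infty$ if there is none. Since $x_n-\omega\le b<y_{n+1}$, there is a smallest $m\le n$ with $x_m-\omega\le y_{m+1}$. We have $x_1-\omega>y_1$, and by minimality $x_i-\omega>x_{i-1}-\omega>y_i$ for $2\le i\le m$. Hence
\[
\Delta=G[x_1,\dots,x_m\mid y_1,\dots,y_m]>0 .
\]
The terms of $F$ with $y\ge y_{m+1}$ vanish at $x_1,\dots,x_m$. The argument of Step 3, with $m$ rows, now gives
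\[
\sum_{y\le a}c_y\,G[x_1,\dots,x_m\mid y,y_2,\dots,y_m]=0 .
\]
The term $y=a$ has modulus $|c_a|\Delta$. By Lemma~\ref{lem:tail}(b) and \eqref{eq:dom}, the others contribute at most $|c_a|\Delta/4$. This is again a contradiction, and \eqref{eq:claim} is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:zerodens}]
Suppose that the zero set has lower density $>1$. For a large integer $R$, every interval $[kR,(k+1)R)$ then contains at least $R+1$ zeros. Select exactly $R+1$ from each. The resulting set $X$ is relatively separated, and $\#(X\cap I)\ge(1+1/R)|I|-2(R+1)$ for all compact intervals $I$. This contradicts Theorem~\ref{tm:zeros} with $Y=\bZ$.
\end{proof}

\subsection{Finite order}

For finite order, sums of translates of $g$ are exponential splines with knots in $Y$. The classical count of their zeros takes the following form, whose proof is recalled in the Appendix.

\begin{lemma}\label{lem:spline}
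Let $g$ have order $r<\infty$, let $Y$ be separated, and let $f=\sum c_yg(\cdot-y)$ with real $0\ne c\in\ell^\infty(Y)$. Then $f\not\equiv0$. Let $U$ be a connected component of the support of $f$.

(a) In every compact interval $I\subseteq U$, $f$ has at most $\#(Y\cap I)+r-1$ zeros.

(b) If $U=[a,b]$ is bounded, then $a,b\in Y$, and $f$ has at most $\#(Y\cap[a,b])-r-1$ zeros in $(a,b)$.
\end{lemma}

\section{Nonuniform sampling above the critical density}\label{sec:samp}

We treat sampling and interpolation at once. We say that $X$ \emph{dominates} $Y$ if there are $\kappa,C>0$ such that
\begin{equation}\label{eq:domin}
\#(X\cap I)-\#(Y\cap I)\ge\kappa|I|-C\quad\text{for all compact intervals } I .
\end{equation}
For separated sets this holds whenever $D^-(X)>D^+(Y)$.

\begin{tm}\label{tm:pairs}
Let $g$ be totally positive of order $r$, let $X,Y$ be separated, and assume that $X$ dominates $Y$.

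(a) If $r=\infty$, then $P_{X,Y}(g)$ is bounded below.

(b) If $r<\infty$, then $P_{X,Y}(g)$ is bounded below if and only if there is $\eps>0$ such that
\begin{equation}\label{eq:local}
\#(X\cap[a+\eps,b-\eps])\ge\#(Y\cap[a,b])-r\quad\text{for all } a<b \text{ in } Y .
\end{equation}
In this case $\eps$ can be chosen in terms of $g$, the separation constants of $X$ and $Y$, and the lower bound of $P_{X,Y}(g)$ on $\ell^2$.
\end{tm}

Counting conditions like \eqref{eq:local} originate in \cite{SW}, and related sufficient conditions for sampling appear in \cite{AG,GS}.

\begin{proof}
\emph{Sufficiency.} Suppose that $P=P_{X,Y}(g)$ is not bounded below on $\ell^\infty$. Then there are real sequences $c^k$ with $\|c^k\|_\infty=1$ and $\|Pc^k\|_\infty\to0$. Choose $t_k\in Y$ with $|c^k_{t_k}|\ge1/2$. By separation and a diagonal argument, we may pass to a subsequence along which $X-t_k$ and $Y-t_k$ converge weakly, that is, point by point on bounded intervals, to separated sets $X'$ and $Y'$. We may also assume that the coefficients attached to the points of $Y-t_k$ converge to a sequence $c\in\ell^\infty(Y')$. Then $0\in Y'$ and $|c_0|\ge1/2$.

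By the decay and uniform continuity of $g$, the functions $\sum_yc_y^kg(\cdot+t_k-y)$ converge locally uniformly to $f=\sum_{y\in Y'}c_yg(\cdot-y)$. Hence $f$ vanishes on $X'$.

For a compact interval $I$ and large $k$, we have $\#(X'\cap I)\ge\#((X-t_k)\cap I)$ and $\#(Y'\cap I)\le\#((Y-t_k)\cap I)+2$. Thus $X'$ dominates $Y'$. If $r=\infty$, this contradicts Theorem~\ref{tm:zeros}.

Now let $r<\infty$ and assume \eqref{eq:local}. Two points $a<b$ of $Y'$ are limits of points $a_k<b_k$ of $Y-t_k$, and for large $k$ the sets $(Y-t_k)\cap[a_k,b_k]$ and $Y'\cap[a,b]$ have the same cardinality. So $(X',Y')$ also satisfies \eqref{eq:local}. Take a component of the support of $f$. If it is unbounded, Lemma~\ref{lem:spline}(a) contradicts \eqref{eq:domin}. If it is bounded, Lemma~\ref{lem:spline}(b) contradicts \eqref{eq:local}.

\emph{Necessity in (b).} Let $\|Pc\|_2\ge A\|c\|_2$, and let $\eps$ be smaller than the separation constant of $X$. Suppose that \eqref{eq:local} fails for $a<b$, and consider $f=\sum_{y\in Y\cap[a,b]}c_yg(\cdot-y)$. On $(b,\infty)$ this function lies in the kernel of $\prod_{\delta_j>0}(1+\delta_jD)$, and on $(-\infty,a)$ it lies in the kernel of $\prod_{\delta_j<0}(1+\delta_jD)$. So $r$ linear conditions on $c$ force $f$ to vanish outside $(a,b)$.

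Because \eqref{eq:local} fails, there is $c\neq0$ that satisfies these conditions and for which $f$ also vanishes on $X\cap[a+\eps,b-\eps]$. At most two points of $X\cap(a,b)$ remain, each within $\eps$ of $a$ or $b$. Hence
\[
A\|c\|_2\le\|Pc\|_2\le2\eps\|f'\|_\infty\le C'\eps\|c\|_2,
\]
where $C'$ depends only on $g$ and the separation of $Y$. Thus \eqref{eq:local} holds if, in addition, $\eps<A/C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:density}]
Apply Theorem~\ref{tm:pairs}(a) to $P_{\Lambda,\bZ}(g)$ for part (a), and to $P_{\bZ,\Lambda}(\check g)$ for part (b).

Let $r<\infty$. The set $\Lambda=\frac12\bZ\setminus(0,r)$ has density $2$, but $(\Lambda,\bZ)$ violates \eqref{eq:local} at $a=0$, $b=r$. A set $\Lambda$ of $r+1$ points in $(0,1)$ has density $0$, but $(\bZ,\Lambda)$ violates \eqref{eq:local}.
\end{proof}

\section{Characterization of sampling sets at all densities}\label{sec:crit}

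Let $Y=\{y_j:j\in\bZ\}$ be separated and enumerated increasingly. For an increasing sequence $(x_j)_{j\in\bZ}$ put $A=(g(x_i-y_j))_{i,j\in\bZ}$ and $A_J=(A_{ij})_{i,j\in J}$, and let
\[
\Delta_J=\det A_J,\qquad\Delta_J^\pm=\det(A_{i,j\pm1})_{i,j\in J}.
\]
The empty determinant is $1$. We call $(x_j)$ \emph{balanced with respect to $Y$} if (B1) and (B2) hold for these minors.

\begin{lemma}\label{lem:sections}
The sequence $(x_j)$ is balanced with respect to $Y$ if and only if all $A_J$ are invertible and there are $C>0$ and $0<q<1$ such that
\begin{equation}\label{eq:decay}
|(A_J^{-1})_{ij}|\le Cq^{|i-j|}\quad\text{for all finite intervals } J \text{ and all } i,j\in J .
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{eq:decay}. Then $\|A_J^{-1}\|_{\infty\to\infty}\le K$ for a fixed $K$, so $\Delta_J\ge K^{-\#J}$. This gives (B1). For $i<j$, Cramer's rule and Fischer's inequality yield
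\[
\Delta^+_{[i,j-1]}=|(A_{[i,j]}^{-1})_{ij}|\,\Delta_{[i,j]}\le Cq^{j-i}\|g\|_\infty\Delta_{[i,j-1]} .
\]
In the same way $\Delta^-_{[i+1,j]}\le Cq^{j-i}\|g\|_\infty\Delta_{[i+1,j]}$. This gives (B2).

Conversely, assume (B1) and (B2). For $i<j$, the identity \eqref{eq:dj} gives
\[
w_{ij}:=\frac{\Delta_{[i,j]}\,\Delta_{[i+1,j-1]}}{\Delta_{[i,j-1]}\,\Delta_{[i+1,j]}}
=1-\frac{\Delta^+_{[i,j-1]}}{\Delta_{[i,j-1]}}\cdot\frac{\Delta^-_{[i+1,j]}}{\Delta_{[i+1,j]}} .
\]
Let $w_d=\inf_iw_{i,i+d}$. Then $0<w_d\le1$ by (B1) and the boundedness of $g$, and $1-w_d\le C^2q^{2d}$ by (B2). Hence $\kappa=\prod_{d\ge1}w_d^{\,d}>0$. For $m\le k<n$ the following product telescopes, and it has at most $d$ factors with $j-i=d$:
\begin{equation}\label{eq:quasi}
\frac{\Delta_{[m,n]}}{\Delta_{[m,k]}\,\Delta_{[k+1,n]}}=\prod_{i=m}^k\prod_{j=k+1}^nw_{ij}\ge\kappa .
\end{equation}
Let $i\le j$ lie in $J=[m,n]$. By Cramer's rule, $|(A_J^{-1})_{ij}|\Delta_J$ is the minor with rows $J\setminus\{j\}$ and columns $J\setminus\{i\}$. We bound this minor by Fischer's inequality, and we bound $\Delta_J$ from below by using \eqref{eq:quasi} at most three times:
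\[
|(A_J^{-1})_{ij}|\le
\frac{\Delta_{[m,i-1]}\,\Delta^+_{[i,j-1]}\,\Delta_{[j+1,n]}}{\kappa^3\,\Delta_{[m,i-1]}\,\Delta_{[i,j-1]}\,\Delta_{\{j\}}\,\Delta_{[j+1,n]}}
\le C'q^{j-i}.
\]
The case $i>j$ is symmetric and uses $\Delta^-_{[j+1,i]}$.
\end{proof}

\begin{tm}\label{tm:bal}
Let $g$ be totally positive, let $X$ be separated, and let $Y$ be as above. Then $P_{X,Y}(g)$ is bounded below if and only if $X$ contains a sequence that is balanced with respect to $Y$. For every such sequence, $A$ is invertible on $\ell^p(\bZ)$ for all $1\le p\le\infty$.
\end{tm}

\begin{proof}
Suppose that $(x_j)\subseteq X$ is balanced. By \eqref{eq:decay}, a subsequence of the matrices $A_{[-R,R]}^{-1}$ converges entrywise to a matrix $B$ with $|B_{ij}|\le Cq^{|i-j|}$. Dominated convergence gives $AB=BA=I$. So $A$ is invertible on every $\ell^p$, and $P_{X,Y}(g)$ is bounded below.

For the converse, let $\|P_{X,Y}(g)c\|_\infty\ge(3/K)\|c\|_\infty$.

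\smallskip\noindent
\textbf{Step 1.} \emph{Selection of nodes} (cf.\ \cite{De,KW}). Fix an integer $R\ge1$. There is a finite set $X_R\subseteq X$ such that $(g(x-y_j))_{x\in X_R,|j|\le R}$ has the lower bound $2/K$ in the sup norm. Replace $g$ by a strictly totally positive approximation, so close that the resulting matrix $M$ has the lower bound $1/K$.

Approximate the last column of $M$ by the other $2R$ columns, optimally in the sup norm. Chebyshev's alternation theorem applies because all minors of $M$ are positive. After normalizing the error, we get a vector $c$ with $\|Mc\|_\infty=1$ such that $Mc$ takes the values $\pm1$ alternately on $2R+1$ rows. Let $B$ be the square matrix formed by these rows. By the checkerboard property,
\[
\|B^{-1}\|_{\infty\to\infty}=\|c\|_\infty\le K .
\]
As the approximations tend to $g$, one choice of rows occurs infinitely often. We obtain points $x^R_{-R}<\dots<x^R_R$ of $X$ such that $A^R=(g(x_i^R-y_j))_{|i|,|j|\le R}$ has an inverse of norm at most $K$.

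\smallskip\noindent
\textbf{Step 2.} \emph{Passage to sections} (cf.\ \cite{BP}). Let $B$ be an invertible totally nonnegative $n\times n$ matrix, and let $B'$ arise by deleting its last row and column. By Fischer's inequality $B'$ is invertible, and
\[
(B^{-1})_{ij}=(B'^{-1})_{ij}+\frac{(B^{-1})_{in}(B^{-1})_{nj}}{(B^{-1})_{nn}}\qquad(i,j<n).
\]
Both terms on the right have the sign $(-1)^{i+j}$ or vanish, so $|(B'^{-1})_{ij}|\le|(B^{-1})_{ij}|$. The same is true if the first row and column are deleted. Hence $\|(A^R_J)^{-1}\|_{\infty\to\infty}\le K$ for all intervals $J\subseteq[-R,R]$.

In particular $g(x_i^R-y_i)\ge1/K$, so $|x_i^R-y_i|\le L$ with $L$ independent of $i$ and $R$. Since $X$ is discrete, a diagonal argument gives an increasing sequence $(x_j)\subseteq X$ with $|x_j-y_j|\le L$ and $\|A_J^{-1}\|_{\infty\to\infty}\le K$ for all $J$.

\smallskip\noindent
\textbf{Step 3.} \emph{Decay of the inverses.} As $Y$ is separated and $|x_j-y_j|\le L$, we have $A_{ij}\le Ce^{-\mu|i-j|}$ for some $\mu>0$. Let $E=\operatorname{diag}(e^{\pm\eta i})_{i\in J}$. For a small $\eta>0$, independent of $J$,
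\[
\|EA_JE^{-1}-A_J\|_{\infty\to\infty}\le C\sum_{d\in\bZ}e^{-\mu|d|}(e^{\eta|d|}-1)\le\frac1{2K}.
\]
Thus $\|EA_J^{-1}E^{-1}\|_{\infty\to\infty}\le2K$ for both signs, and $|(A_J^{-1})_{ij}|\le2Ke^{-\eta|i-j|}$. By Lemma~\ref{lem:sections}, the sequence $(x_j)$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:critical}]
Take $y_j=j$ in Theorem~\ref{tm:bal}. This gives (b), and it shows that balanced sequences are complete interpolating. If $\Lambda$ is complete interpolating, it contains a balanced sequence $\Lambda'$. A point of $\Lambda\setminus\Lambda'$ would give, by interpolation, a nonzero $f\in V^p(g)$ that vanishes on $\Lambda'$. Hence $\Lambda=\Lambda'$.
\end{proof}

\begin{remark}\label{rem:avd}
(i) If $g$ is strictly totally positive and $(\lambda_j)$ is separated, then by compactness (B1) is equivalent to $\sup_j|\lambda_j-j|<\infty$. For $g(x)=e^{-ax^2}$, extracting factors from the rows and columns gives
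\[
\frac{\Delta_J^\pm}{\Delta_J}=\exp\Big(2a\sum_{j\in J}\big(\pm(\lambda_j-j)-\tfrac12\big)\Big).
\]
So (B2) holds if and only if $\sup_{\#J=n}\big|\frac1n\sum_{j\in J}(\lambda_j-j)\big|<\frac12$ for some $n$. This is the condition of \cite{BBG}.

(ii) For $g(x)=e^{-|x|}$, the values $f(j)$ form an arbitrary $\ell^p$-sequence, and
\[
f(j+t)\sinh1=f(j)\sinh(1-t)+f(j+1)\sinh t\qquad(0\le t\le1).
\]
If $t_j\in(0,1)$ has period $3$, then $\{j+t_j\}$ is therefore complete interpolating if and only if $\prod_{j=1}^3\sinh t_j\ne\prod_{j=1}^3\sinh(1-t_j)$. Both outcomes occur among sequences with mean $1/2$.

(iii) Applied to $P_{\bZ,\Lambda}(\check g)$, Theorem~\ref{tm:bal} characterizes the interpolating sets that are unbounded in both directions.
\end{remark}

\section{Gabor frames with totally positive windows}\label{sec:gabor}

\begin{proof}[Proof of Theorem~\ref{tm:gabor}]
A dilation maps $\cG(g,\Lambda\times\beta\bZ)$ to a multiple of $\cG(g(\cdot/\beta),\beta\Lambda\times\bZ)$, so we may take $\beta=1$. Translating $g$ does not affect the frame or Riesz property. The stated conditions are invariant under $\Lambda\mapsto-\Lambda$, so we may consider $\cG(g,(-\Lambda)\times\bZ)$.

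The density conditions are necessary by Proposition~\ref{prop:known}(c), and we assume them from now on. For $r=\infty$, the theorem follows from Proposition~\ref{prop:known}(b) and Theorem~\ref{tm:pairs}(a). Let $r<\infty$.

(a) By Proposition~\ref{prop:known}(b) and Theorem~\ref{tm:pairs}(b), we have a frame if and only if all pairs $(\Lambda+x,\bZ)$ satisfy \eqref{eq:local} with a common $\eps\in(0,1/2]$. Put $m=b-a+1-r$. The condition then says that, for every $m\ge1$, each closed interval of length $m+r-1-2\eps$ contains at least $m$ points of $\Lambda$. Equivalently,
\begin{equation}\label{eq:gap}
\lambda_{j+m}-\lambda_j\le m+r-1-2\eps\quad\text{for all } j \text{ and all } m\ge1 .
\end{equation}
Since $D^-(\Lambda)>1$, we have $\sup_j(\lambda_{j+m}-\lambda_j)\le m$ for all large $m$. For those $m$, \eqref{eq:gap} is automatic because $r\ge2$. Only finitely many $m$ remain, so \eqref{eq:gap} holds for some $\eps$ exactly when the strict inequalities in (a) hold.

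(b) In the same way, we have a Riesz sequence if and only if for some $\eps\in(0,1/2]$
\[
\#\big(\bZ\cap[\lambda_j+x+\eps,\lambda_{j+m}+x-\eps]\big)\ge m+1-r
\]
for all $x$, $j$, and $m\ge1$. For $m<r$ this is void, and the inequality in (b) holds by separation. For $m\ge r$ it holds for all $x$ if and only if $\lambda_{j+m}-\lambda_j\ge m+1-r+2\eps$. Since $D^+(\Lambda)<1$, we have $\inf_j(\lambda_{j+m}-\lambda_j)\ge m$ for all large $m$. Again only finitely many $m$ matter, and (b) follows.
\end{proof}

\begin{remark}\label{rem:nonsep}
A relatively separated set $\Lambda$ generates a frame if and only if some separated subset does. To see this, take $\beta=1$ and let $\Lambda'$ be a maximal $\eta$-separated subset, where $\eta\le1/2$. Assign to each $\lambda\in\Lambda$ a point of $\Lambda'$ within distance $\eta$. Each point of $\Lambda'$ is used at most $K$ times, with $K$ independent of $\eta$. The decay of $g'$ and Schur's test give
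\[
\|P_{\Lambda+x,\bZ}(g)c\|_2\le K^{1/2}\|P_{\Lambda'+x,\bZ}(g)c\|_2+C\eta\|c\|_2
\]
uniformly in $x$. Now take $\eta$ small and apply Proposition~\ref{prop:known}(b).
\end{remark}

\section{Appendix}

\subsection{Monotonicity of quotients of determinants}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
By approximation we may assume that $G$ is strictly totally positive. One passes from $(\bx,\by)$ to $(\bx^*,\by^*)$ by moving $x_n,\dots,x_1$ and then $y_{n-1},\dots,y_1$ to the right, one at a time, and no point crosses its neighbor. So it suffices to show that $Q=G[\bx\mid\by,t]/G[\bx\mid\by,b]$ does not decrease under one such move.

Suppose that $x_i$ moves to $x_i'>x_i$, and let $\bx'$ be the new tuple. Consider the matrix of size $n+1$ with rows $\bx\cup\{x_i'\}$ and columns $(\by,b,t)$. Apply \eqref{eq:dj} to its rows $x_i,x_i'$ and columns $b,t$. The left side is positive, so
\[
G[\bx\mid\by,b]\,G[\bx'\mid\by,t]-G[\bx\mid\by,t]\,G[\bx'\mid\by,b]>0 .
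\]

Suppose next that $y_j=y$ moves to $y'$, where $y<y'<b$. Write $\langle u,v\rangle$ for the determinant with rows $\bx$ whose columns are $u$, $v$, and the $n-2$ unmoved points of $\by$, all in increasing order. The three-term Pl\"ucker relation is
\[
\langle y,b\rangle\langle y',t\rangle=\langle y,y'\rangle\langle b,t\rangle+\langle y,t\rangle\langle y',b\rangle .
\]
All factors are positive, so $\langle y',t\rangle/\langle y',b\rangle>\langle y,t\rangle/\langle y,b\rangle$.
\end{proof}

\subsection{Zeros of exponential splines}

\begin{proof}[Proof of Lemma~\ref{lem:spline}]
Let $\delta_1,\dots,\delta_r$ be the nonzero parameters, and put $f_k=\prod_{j\le k}(1+\delta_jD)f$. For $k\le r-2$, the function $f_k$ is Lipschitz. The function $f_{r-1}$ is a constant multiple of $e^{-x/\delta_r}$ on each component of $\bR\setminus Y$, and it has a jump of size $c_y/|\delta_r|$ in absolute value at $y$. Hence $f\not\equiv0$, and $f_{r-1}$ can change sign only across points of $Y$. Also $f$ is real-analytic off $Y$. So the finite endpoints of $U$ belong to $Y$, and $f$ vanishes identically on no subinterval of $U$.

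(a) Suppose that $f$ has $M$ zeros in $I$. Between two successive ones, $(e^{x/\delta_1}f)'$ takes both signs, so $f_1$ has at least $M-1$ sign changes in $I$. By the mean value theorem, each further factor loses at most one sign change. Thus $f_{r-1}$ has at least $M-r+1$ sign changes in $I$, and $M-r+1\le\#(Y\cap I)$.

(b) Suppose that $f$ has $M$ zeros in $(a,b)$. It also vanishes at $a$ and $b$, so $f_1$ has at least $M+1$ sign changes in $(a,b)$. For $k\le r-2$, the function $f_k$ vanishes at $a$ and $b$, because $f$ vanishes just outside $[a,b]$. So each further factor gains at least one sign change. Thus
\[
M+r-1\le\#(Y\cap(a,b))=\#(Y\cap[a,b])-2 .\qedhere
\]
\end{proof}

\end{document}
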